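\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\cb}{\mathbf{c}}
\newcommand{\tb}{\mathbf{t}}
\newcommand{\wb}{\mathbf{w}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\PR}{\mathrm{P}_{\RR}}
\newcommand{\MECS}{\mathrm{MECS}}

\title{Impossibility Results for Minimum Enclosing Convex Shapes\\
and Conic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

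\begin{document}
\maketitle

\begin{abstract}
Given a set of points and a convex shape, the Minimum Enclosing Convex Shape
(MECS) problem asks how much the shape must be magnified before one of its
translates contains the points. For polytopes this is a linear program, and
linear programs are now known to be solvable in strongly polynomial time. We
prove, unconditionally, that no strongly polynomial algorithm exists once the
shape may also have cylindrical walls. The same holds for deciding the
feasibility of convex quadratically constrained, second-order cone and
semidefinite programs. The result covers randomized algorithms that extract
roots of polynomials exactly, and operation counts that grow like
$L^{1-\delta}$ in the bit length $L$. We then drop the bound on the size of
intermediate numbers. Assuming that factoring is hard, MECS with walls modeled
on a fixed convex body $C$ is solvable in polynomially many arithmetic
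operations if and only if $C$ is a polytope, and semidefinite feasibility is
not in $\PR$. The proofs combine the algebraic degree of the optimal value with
a method from transcendental number theory and with reduction modulo primes.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Given a finite set $S\subset\RR^d$ and a convex shape $K$, the minimum
enclosing convex shape (MECS) problem is to find the smallest magnification of
$K$ that has a translate containing $S$. \citet{SVZ11} gave first-order
algorithms for two shapes, with $O(1/\sqrt\epsilon)$ iterations for the
Euclidean ball and $O(1/\epsilon)$ iterations for a polytope. They asked what
can be done for other convex shapes, and how to characterize the tractable
problems. Approximation rates for such problems have since improved
\citep[see][]{KOS26}. Here we study the exact form of their question.

The benchmark for exact algorithms is strong polynomiality: the number of
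arithmetic operations is polynomial in the dimensions alone, and all
intermediate numbers have polynomial bit length. For a polytope, MECS is a
linear program. Whether linear programs can be solved in polynomially many
arithmetic operations was the ninth problem of \citet{Smale98}.
\citet{OpenAI26} settled it with a strongly polynomial algorithm, which
\citet{LTF26} made faster. The next classes of convex programs are the
quadratically constrained, second-order cone (SOCP) and semidefinite (SDP)
programs. \citet{Ramana97} placed SDP feasibility in
$\mathrm{NP}_\RR\cap\mathrm{coNP}_\RR$, and \citet{PK97} showed that
polynomially many arithmetic operations suffice when the number of variables or
the matrix order is fixed. As far as we know, it has remained open whether the
general problem is in $\PR$, and whether it is strongly polynomial.

The known obstructions do not decide this. \citet{Hochbaum94}, using a bound of
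\citet{Renegar87}, ruled out strongly polynomial algorithms that \emph{output}
accurate solutions of nonlinear convex programs. That obstruction appears
already in fixed dimension, where the decision problem takes $O(1)$ operations.
The optimal value of a conic program can also have exponential algebraic degree
\citep{NRS10}, and degree gives lower bounds in models that charge for it
\citep{CSS94}. The strongly polynomial model does not. For $x\ge2$ the
predicate $x^{2^n}\ge z$ has exponential degree, yet squaring at most $n$ times
and stopping as soon as $z$ is reached decides it in strongly polynomial time.

We show that the decision problems themselves have \textbf{no strongly
polynomial algorithm}, in the model in which linear programming was solved.
This uses no complexity assumption. It holds for MECS with flat and cylindrical
walls, and for all three classes of programs above. The hard instances compare
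a sum of square roots with a threshold, a special case of SDP noted by
\citet{Goemans98}; see also \citet{Elder26}. They have many ties of small bit
length. At a typical tie, an algorithm must test a function that vanishes on
all nearby ties. If its numbers stay short on nearby inputs, then this function
is algebraic of polynomial degree, which is too small for that.

Our second result removes the restriction on bit length and classifies the
shapes. Fix any convex body $C$, and allow flat walls together with walls that
are linear preimages of $C$. Assuming that factoring is hard, MECS is in $\PR$
\textbf{if and only if $C$ is a polytope}. In particular SOCP and SDP
feasibility are not in $\PR$, and this consequence also follows from the
$\tau$-conjecture of \citet{SS95}. An unconditional proof would separate $\PR$
from $\mathrm{NP}_\RR$. The idea of turning a fast real algorithm into a short
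program for a highly divisible integer comes from Shub and Smale's work over
$\CC$. The link between such programs and factoring on average is due to
\citet{Lipton94}.

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:round} proves the
unconditional bound and discusses its scope, and Section~\ref{sec:general}
proves the classification. Section~\ref{sec:app} gives applications to conic
programming and machine learning, and Section~\ref{sec:concl} lists open
problems. The technical proofs are in Appendices~\ref{app:lemmas}
and~\ref{app:factoring}.

\section{Definitions and Preliminaries}
\label{sec:prelim}

Bold letters denote vectors and matrices, $[n]=\{1,\dots,n\}$, and logarithms
are binary. A convex body is a compact convex set with the origin in its
interior.

\begin{definition}
Fix a convex body $C\subset\RR^k$. An instance of $\MECS(C)$ consists of a
finite set $S\subset\RR^d$ and a shape
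\[
 K=\{\xb\in\RR^d:\ \inner{\wb_j}{\xb}\le1\text{ for all }j,\quad
 \Ab_i\xb\in C\text{ for all }i\},
\]
given by the vectors $\wb_j$ and the $k\times d$ matrices $\Ab_i$. The question
is whether some translate of $K$ contains $S$.
\end{definition}

Other magnifications are tested by rescaling $S$. Without the matrices $\Ab_i$
this is the polytope problem of \citet{SVZ11}.

\begin{definition}
The \emph{size} of a real algebraic number is $\max\{e,\log H\}$, where $e$ is
the degree of its primitive minimal polynomial over $\ZZ$ and $H$ is the
largest absolute value of a coefficient.
\end{definition}

For a rational number this is, up to a constant factor, its bit length in
lowest terms. By Cauchy's bound, a nonzero number $\alpha$ of size at most $B$
and all its conjugates satisfy
\begin{equation}
\label{eq:cauchy}
 2^{-B-1}\le|\alpha|\le2^{B+1}.
\end{equation}

We use the Schwartz--Zippel lemma: a nonzero polynomial of degree $D$ vanishes
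on at most a fraction $D/W$ of a grid with $W$ values per coordinate. We also
use the following classical facts. The degree of an affine complex variety is
the sum of the degrees of its irreducible components.

\begin{lemma}
\label{lem:classical}
\leavevmode
\begin{enumerate}
\item \citep{Heintz83} We have $\deg(V\cap V')\le\deg V\cdot\deg V'$. If
$\dim V<m$, then a linear image of $V$ in $\CC^m$ lies in the zero set of a
nonzero polynomial of degree at most $\deg V$.
\item \citep{Besicovitch40} For distinct primes $p_i$, the field
$\QQ(\sqrt{p_1},\dots,\sqrt{p_n})$ has degree $2^n$. Hence
$\sum_i q_i\sqrt{p_i}$ has degree $2^n$ for nonzero rationals $q_i$.
\item \citep{Klee59} A convex body is a polytope if all its two-dimensional
sections through the origin are polygons.
\end{enumerate}
\end{lemma}

\subsection{The Arithmetic Framework}
\label{sec:model}

An \emph{algorithm} consists of one computation tree, possibly infinite, for
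each number $N\ge2$ of real inputs. No uniformity is required. Leaves carry
answers, and every other node performs one of these operations:
\begin{enumerate}
\item Produce a rational constant, or apply $+,-,\times,\div$ to inputs or
earlier values. Divisors must be nonzero.
\item Branch three ways on the sign of an earlier value, or two ways on a fair
coin. An input is tested by first adding $0$ to it.
\item Given the coefficients of a monic polynomial of degree $k\ge2$ with
nonzero discriminant, produce the discriminant and the $j$-th smallest real
root, which must exist. This \emph{root step} counts as $k$ operations.
\end{enumerate}
An algorithm decides a problem if on every rational instance it is correct with
probability greater than $1/2$.

\begin{definition}
\label{def:sublinear}
An algorithm is \emph{sublinear} if there are an integer $c\ge1$ and a
$\delta>0$ with the following property. On $N$ rational inputs of size at most
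$L$, every run makes at most $N^cL^{1-\delta}$ operations and produces values
of size at most $(NL)^c$. It is \emph{strongly polynomial} if this holds with
$\delta=1$, without coins or root steps.
\end{definition}

This notion of strong polynomiality is the one used by \citet{LTF26}, except
that we do not ask for uniformity. The class $\PR$ \citep{BSS89} consists of
the problems decided on all real inputs by one deterministic program, with
finitely many real constants, in polynomially many field operations and sign
tests. It places no bound on the size of the numbers.

\begin{theorem}[\citealp{OpenAI26}; {\citealp[Theorem~1]{LTF26}}]
\label{thm:lp}
A linear program with $m$ constraints, $n$ variables and real data can be
solved, or found infeasible or unbounded, by a uniform deterministic algorithm
in $O(nm^2+m^{50})$ operations. On rational data all intermediate numbers have
polynomial bit length.
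\end{theorem}

\section{Minimum Enclosing Shapes with Round Walls}
\label{sec:round}

\subsection{Formulation as a Sum of Square Roots}

\begin{lemma}
\label{lem:two}
Feasibility of a system $\Ab_i\xb\in C$, $\inner{\wb_j}{\xb}\le\beta_j$ reduces
to $\MECS(C)$ with $|S|=2$, using $O(1)$ field operations per coefficient.
\end{lemma}
\begin{proof}
After dividing the $j$-th inequality by $1+\beta_j^2$ we may assume
$\beta_j<1$. Add a coordinate $s$, and define $K$ by $\Ab_i\xb\in C$ and
$\inner{\wb_j}{\xb}\pm(1-\beta_j)s\le1$. Let
$S=\{(\mathbf0,1),(\mathbf0,-1)\}$. Then $S+(\xb,s)\subseteq K$ if and only if
$\Ab_i\xb\in C$ and $\inner{\wb_j}{\xb}\le\beta_j-(1-\beta_j)|s|$ for all
$i,j$. The best choice is $s=0$.
\end{proof}

For $r\in\{1,3\}$ let $\mathrm{Roots}_r$ be the following problem. Given
$a_1,\dots,a_n\in[2,3]$ and $z$, decide whether
\begin{equation}
\label{eq:roots}
 \sum_{i=1}^n a_i^{r/2}\ge z .
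\end{equation}
On a \emph{tie}, where equality holds, either answer is accepted, but the
resource bounds still apply.

Let $C$ be the unit disc and put $u_i=(a_i-1)/(a_i+1)$. The largest $y_i$ with
$(u_i,y_i)\in C$ is $2\sqrt{a_i}/(a_i+1)$. So the system
\begin{equation}
\label{eq:disc}
 (x_i,y_i)\in C,\qquad x_i=u_i,\qquad \sum_i\tfrac12(a_i+1)y_i\ge z
\end{equation}
is feasible exactly when \eqref{eq:roots} holds with $r=1$.

\begin{theorem}
\label{thm:main}
Neither $\mathrm{Roots}_1$ nor $\mathrm{Roots}_3$ has a sublinear algorithm.
Consequently, when $C$ is the unit disc, $\MECS(C)$ has no sublinear algorithm,
and in particular no strongly polynomial one.
\end{theorem}

Each operation is analytic near the operands to which it is applied. So a value
produced in a run on $\xb$ defines an analytic function $v$ near $\xb$,
obtained by repeating the same operations on a perturbed input. We need three
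lemmas about these functions, all proved in Appendix~\ref{app:lemmas}.

\begin{lemma}[Generic inputs]
\label{lem:generic}
Fix an algorithm, an integer $T\ge1$, and a polynomial map
$\phi:\RR^m\to\RR^N$ of degree at most $3$. There is a nonzero polynomial
$\Theta$ of degree less than $(100T)^T$ with the following property. If
$\Theta(\tb)\ne0$, and a value $v$ produced within the first $T$ operations of
a run on $\phi(\tb)$ is zero, then $v\circ\phi$ vanishes identically near
$\tb$.
\end{lemma}

\begin{lemma}[Stability]
\label{lem:stable}
There is an absolute integer $c_0\ge2$ with the following property. Suppose a
run on $\xb$ makes at most $T$ operations, and its inputs and values have size
at most $B$, where $T,B$ are positive integers. Let $U$ be the closed complex
polydisc of radius $\rho=2^{-c_0BT^4}$ around $\xb$. Then every value $v$
extends analytically to a neighborhood of $U$, and
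$|v(\xb')-v(\xb)|\le2^{-B-2}$ on $U$. At a real point $\xb'\in U$ the same
operations are defined and produce $v(\xb')$.
\end{lemma}

\begin{lemma}[Short values force low degree]
\label{lem:algebraic}
For every integer $c\ge1$ there is an $E_0$ such that the following holds for
all integers $E\ge E_0$. Let $f$ be analytic near the disc $|\zeta|\le4$,
bounded by $1$ on it, and real at its real points. Suppose that $f(j/2^k)$ is
algebraic of size at most $(Ek)^c$ for all $k\ge1$ and $j\in[2^k]$. Then
$\Psi(\zeta,f(\zeta))\equiv0$ for some nonzero $\Psi\in\ZZ[\zeta,Y]$ of degree
less than $E^{16c}$ in each variable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second assertion follows from the first by \eqref{eq:disc} and
Lemma~\ref{lem:two}. Suppose that $\mathrm{Roots}_r$ has a sublinear algorithm
with constants $c,\delta$. Let $n$ be large and $N=n+1$. Below, $\poly(n)$
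denotes a polynomial depending only on $c$ and $\delta$.

\emph{Step 1: a short generic tie.} Let $L_0$ be a fixed power of $n$, and put
\[
 T=\lceil N^cL_0^{1-\delta}\rceil,\qquad u=\lceil T\log(100T)\rceil,\qquad
 B=(NL_0)^c .
\]
We choose the power so high that $L_0\ge3u+12+\log n$. Apply
Lemma~\ref{lem:generic} to
\[
 \phi(\tb)=\Bigl(t_1^2,\dots,t_n^2,\ \sum_it_i^r\Bigr).
\]
Since $\deg\Theta<2^u$, there is a $\tb$ with $\Theta(\tb)\ne0$ and all
$t_i\in\{3/2+j2^{-u-3}:j\in[2^u]\}$. The input $\xb=(\ab^0,z^0)=\phi(\tb)$ is a
tie. Its entries have size at most $L_0$, and $2.25<a_i^0<2.65$. So every run
on $\xb$ satisfies the hypotheses of Lemma~\ref{lem:stable}. Let $\rho$ and $U$
be as in that lemma. Then $\log(1/\rho)\le\poly(n)$, and every real point of
$U$ is a legal instance.

\emph{Step 2: a test that vanishes on all nearby ties.} Call a sign test in a
run on $\xb$ \emph{critical} if its value vanishes at $\xb$ but not identically
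on $U$. By \eqref{eq:cauchy} and Lemma~\ref{lem:stable}, every other test has
constant sign on the real points of $U$. If no run on $\xb$ had a critical
test, then the rational inputs $(\ab^0,z^0-\rho)$ and $(\ab^0,z^0+\rho)$ would
have the same distribution of answers. This is impossible, since their correct
answers differ.

Fix a run that has a critical test, and let $v$ be the value in its first one.
With the same coins, the run on any real $\xb'\in U$ reaches this test and
produces $v(\xb')$ within $T$ operations. Also $|v|\le1$ on $U$.

By the choice of $\tb$, the function $v\circ\phi$ vanishes near $\tb$. Consider
the real box $Q=\{\ab:\|\ab-\ab^0\|_\infty\le\rho/(24n)\}$. The derivative of
$a^{r/2}$ is at most $3$ on $[2,3]$, so
$|\sum_ia_i^{r/2}-z^0|\le\rho/8$ on $Q$. Analytic continuation gives
\begin{equation}
\label{eq:vanish}
 v\Bigl(\ab,\sum_ia_i^{r/2}\Bigr)=0\qquad\text{for all }\ab\in Q.
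\end{equation}

\emph{Step 3: a line whose tie has large degree.} Let $p_1,\dots,p_n$ be the
first $n$ primes. Apply Lemma~\ref{lem:generic} to
$\phi'(\mathbf s,z)=(p_1s_1^2,\dots,p_ns_n^2,z)$, obtaining $\Theta'$. The
conditions
\[
 s_i>0,\qquad(p_1s_1^2,\dots,p_ns_n^2)\in Q,\qquad|z-z^0|\le\rho/8
\]
define a box whose sides have length at least $2^{-\poly(n)}$. Each side
contains $2^u$ dyadic rationals of size $\poly(n)$. From this grid choose
$(\mathbf s,z_1)$ with $\Theta'(\mathbf s,z_1)\ne0$, and put $a_i=p_is_i^2$.
Then $v(\ab,z_1)\ne0$. Otherwise $v\circ\phi'$ would vanish near
$(\mathbf s,z_1)$, where $\phi'$ is a local diffeomorphism, and $v$ would
vanish on all of $U$.

Define
\[
 f(\zeta)=v\bigl(\ab,\ z_1+\rho\zeta/8\bigr)\quad(|\zeta|\le4),\qquad
 \zeta^*=\frac8\rho\Bigl(\sum_ia_i^{r/2}-z_1\Bigr).
\]
The argument of $v$ stays in $U$. We have $f(0)\ne0$ and $|\zeta^*|\le2$, and
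$f(\zeta^*)=0$ by \eqref{eq:vanish}. Each $a_i^{r/2}$ is a nonzero rational
multiple of $\sqrt{p_i}$. So $\zeta^*$ has degree $2^n$ over $\QQ$ by
Lemma~\ref{lem:classical}.

\emph{Step 4: the contradiction.} For $j\in[2^k]$, the algorithm produces
$f(j/2^k)$ on a rational input whose entries have size at most $\poly(n)+k$.
This value therefore has size at most $(Ek)^c$, for some integer $E$ with
$E_0\le E\le\poly(n)$ that does not depend on $j$ or $k$.
Lemma~\ref{lem:algebraic} gives a relation $\Psi(\zeta,f(\zeta))\equiv0$. Since
$f\not\equiv0$, we may divide $\Psi$ by a power of $Y$ and assume
$\Psi(\zeta,0)\not\equiv0$. But $\Psi(\zeta^*,0)=0$, so
$2^n<E^{16c}\le\poly(n)$. This is false for large $n$.
\end{proof}

\subsection{Strongly versus Weakly Polynomial: Scope of the Bound}
\label{sec:scope}

The exponent of $L$ in Theorem~\ref{thm:main} is optimal. In $O(NL)$
operations, on numbers of size $O(L)$, a tree can find the continued fraction
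of every input, locating each partial quotient by doubling and bisection. It
then knows the input exactly, and the answer can be stored at the leaf.

The theorem concerns algorithms that see their input through the operations of
Section~\ref{sec:model}. It does not cover algorithms that are told $L$, that
round to integers at unit cost, or that inspect numerators and denominators, as
some definitions of strong polynomiality allow. It measures an irrational value
by its minimal polynomial, so it does not cover storage as a symbolic
expression. It also says nothing about polynomial time on a Turing machine,
where these problems lie in the counting hierarchy \citep{Meiburg26}. Finally,
it is consistent with the fast unit-cost algorithm of \citet{Tiwari92} for sums
of square roots of integers, which uses exponentially long numbers.

\section{Minimum Enclosing Shapes with Arbitrary Walls}
\label{sec:general}

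We now allow numbers of any size and walls of any kind. The \emph{factoring
assumption} states the following. If $p,p'$ are independent uniform primes not
exceeding $2^\ell$, then every family of Boolean circuits of size $\poly(\ell)$
finds a prime factor of $pp'$ with probability tending to $0$. The
\emph{$\tau$-conjecture} states that a nonzero polynomial in $\ZZ[z]$, computed
from $1$ and $z$ by $s$ ring operations, has at most $\poly(s)$ integer roots.

\begin{theorem}
\label{thm:dichotomy}
Let $C$ be a convex body. If $C$ is a polytope, then $\MECS(C)\in\PR$.
Otherwise, under the factoring assumption, $\MECS(C)\notin\PR$, even for two
points.
\end{theorem}

\subsection{Formulation as a Sum of Algebraic Functions}

Let $g$ be real analytic on an open interval $I$. Suppose that
$m(a,g(a))\equiv0$ for an irreducible $m\in\RR[a,y]$ that is monic of degree
$e\ge2$ in $y$. The problem $\mathrm{Sum}(g)$ is to decide, given $a_i\in I$,
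$c_i>0$ and $z$, whether $\sum_{i=1}^nc_ig(a_i)\ge z$.

\begin{theorem}
\label{thm:sum}
If $\mathrm{Sum}(g)\in\PR$, then the factoring assumption is false. If moreover
$g(a)=\sqrt a$, then the $\tau$-conjecture is false as well.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:factoring}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
If $C$ is a polytope, the conditions on the translation are polynomially many
linear inequalities, and Theorem~\ref{thm:lp} applies.

Suppose that $C$ is not a polytope and that the two-point problem is in $\PR$.
By Lemma~\ref{lem:two}, membership in $C$ is decided in a bounded number of
operations. So $C$ is semialgebraic. By Lemma~\ref{lem:classical}, some planar
section $C'$ through the origin is not a polygon. Its boundary is a finite
union of points and analytic algebraic arcs. One of these arcs is not a
segment, so it lies on an irreducible curve $m=0$ of degree $e\ge2$.

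Choose a basis $\mathbf p,\mathbf q$ of the plane, with coordinates $(a,y)$,
such that $\mathbf q$ is transversal to the arc at some point and is not a zero
of the leading form of $m$. Then $m$ can be taken monic of degree $e$ in $y$.
After changing the sign of $\mathbf q$ if necessary, a subarc is the graph of
\[
 g(a)=\max\{y:\ a\mathbf p+y\mathbf q\in C\}
\]
over an open interval $I$. For $a_i\in I$ and $c_i>0$, the system
\[
 x_i\mathbf p+y_i\mathbf q\in C,\qquad x_i=a_i,\qquad\sum_ic_iy_i\ge z
\]
is feasible exactly when $\sum_ic_ig(a_i)\ge z$. Lemma~\ref{lem:two} gives
$\mathrm{Sum}(g)\in\PR$, and Theorem~\ref{thm:sum} applies.
\end{proof}

\section{Applications to Conic Programming and Machine Learning}
\label{sec:app}

The reductions below use $\poly(n)$ field operations and produce numbers of
size $O(nL)$. They therefore preserve sublinearity.

\subsection{Deciding Conic Feasibility}

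\begin{corollary}
\label{cor:conic}
None of the following problems has a sublinear algorithm, and hence none is
strongly polynomial:
\begin{enumerate}
\item feasibility of a system of convex quadratic inequalities;
\item SOCP feasibility, even with cones of dimension at most three;
\item SDP feasibility, even with diagonal blocks of order at most two;
\item approximating the value of an SOCP or SDP within $1/3$, given that this
value is $0$ or $1$.
\end{enumerate}
Under either the factoring assumption or the $\tau$-conjecture, none of them is
in $\PR$.
\end{corollary}
\begin{proof}
For $a_i,c_i>0$, the system $y_i^2\le a_i$, $\sum_ic_iy_i\ge z$ is feasible
exactly when $\sum_ic_i\sqrt{a_i}\ge z$. Moreover,
\[
 y_i^2\le a_i
 \iff\|(2y_i,\ a_i-1)\|_2\le a_i+1
 \iff\begin{pmatrix}a_i&y_i\\y_i&1\end{pmatrix}\succeq0 .
\]
For the last item, maximize $s$ subject to $s\le1$,
$\sum_ic_iy_i\ge zu+s$ and $\|(2y_i,(a_i-1)u)\|_2\le(a_i+1)u$. The value is $1$
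if $\sum_ic_i\sqrt{a_i}>z$ and $0$ otherwise. Apply Theorem~\ref{thm:main} with
all $c_i=1$, and Theorem~\ref{thm:sum}, whose proof also permits either answer
on ties.
\end{proof}

\subsection{Enclosing Balls, Margins and Polytope Distance}

\citet{SVZ11} also treat the maximum margin and polytope distance problems. In
the Euclidean norm, these and the enclosing ball problem have rational squared
optimal values, and our lower bound does not apply. It applies to all three in
the $\ell_3$ norm, although membership in the $\ell_3$ ball is easy to test.

\begin{corollary}
No sublinear algorithm compares a given number with the cube of
\begin{enumerate}
\item the radius of the smallest $\ell_3$ ball enclosing three points of
$\RR^d$;
\item the $\ell_3$ distance from the origin to
$\mathrm{conv}\{\xb_1,\dots,\xb_n\}$; or
\item the margin $\max_{\|\wb\|_{3/2}\le1}\min_i\inner{\wb}{\xb_i}$.
\end{enumerate}
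\end{corollary}
\begin{proof}
We reduce from $\mathrm{Roots}_3$. For the first item let $d=3n$ and
$b_i=a_i/2$. In the $i$-th block of coordinates the three points are
$(0,1,b_i)$, $(1,b_i,0)$ and $(b_i,0,1)$. Put
$\psi_i(t)=|t|^3+|t-1|^3+|t-b_i|^3$. From any center, the average of the three
cubed distances is at least $\sum_i\min\psi_i$. All three equal this sum when
each coordinate in block $i$ minimizes $\psi_i$.

On $(0,1)$ we have $\psi_i'(t)=3(t^2-(1-t)^2-(b_i-t)^2)$. This vanishes at
$t=1+b_i-\sqrt{a_i}\in(0,1)$. Substituting gives the cubed radius
\[
 \sum_i3b_i(1+b_i)-2\sum_ia_i^{3/2}.
\]

For the other two items take $\xb_i=\mathbf e_i/a_i$. The convex hull is
$\{\xb\ge0:\inner{\ab}{\xb}=1\}$, whose distance from the origin is
$1/\|\ab\|_{3/2}$ by H\"older's inequality. A margin $\gamma\ge0$ requires
$w_i\ge\gamma a_i$ for all $i$, so the best margin is the same number. Its cube
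is $(\sum_ia_i^{3/2})^{-2}$, which we compare with $z^{-2}$ when $z>0$.
\end{proof}

\section{Conclusions and Future Work}
\label{sec:concl}

The strongly polynomial algorithm for linear programming has no analogue for
convex quadratic constraints, SOCP or SDP. Under the factoring assumption,
every fixed convex body other than a polytope makes the enclosing problem
intractable over the reals, even with numbers of unbounded size.

Three questions remain. First, Theorem~\ref{thm:main} needs many rational ties,
and a wall bounded by a curve of high genus has few rational points. We do not
know an unconditional bound for all such walls. Second,
Theorem~\ref{thm:dichotomy} does not allow root steps, and we know no
superpolynomial bound for SDP when root steps and unbounded numbers are both
available. Third, the complexity of these problems on a Turing machine is still
open. Our results show that a polynomial time algorithm for them would have to
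make essential use of the encoding of its input.

\appendix
\section*{Appendix}

\section{Proofs of Lemmas \ref{lem:generic}, \ref{lem:stable} and
\ref{lem:algebraic}}
\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
Fix an initial path of the tree with at most $T$ operations. There are at most
$3^{T+1}$ such paths. Introduce one variable $w$ for each value on the path,
and one equation defining it. The equation has one of the forms
\[
 w=\text{const},\quad w=u\pm u',\quad w=uu',\quad wu'=u,\quad
 w=\mathrm{disc}(u_0,\dots,u_{k-1}),\quad w^k+\sum_{j<k}u_jw^j=0 .
\]
Substitute $\phi(\tb)$ for the inputs. There are at most $T$ equations, each of
degree at most $6T$. So they define a complex variety $V$ of degree at most
$(6T)^T$.

Consider an $m$-dimensional component $V'$ of $V$ and a variable $w$ that does
not vanish identically on $V'$. Then $V'\cap\{w=0\}$ has dimension less than
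$m$. By Lemma~\ref{lem:classical}, its projection to the coordinates $\tb$ lies
in the zero set of a nonzero polynomial of degree at most $\deg V'$. Let
$\Theta$ be the product of these polynomials over all paths, components and
variables. Its degree is at most $3^{T+1}T(6T)^T<(100T)^T$.

A run on $\phi(\tb)$ gives a point of the corresponding $V$. At this point the
Jacobian with respect to the variables $w$ is triangular. Its diagonal is
nonzero, because divisors are nonzero and roots are simple. So near the point
$V$ is the graph of the analytic values, and the point lies on a unique
component $V'$, of dimension $m$. If a value is zero and $\Theta(\tb)\ne0$,
then its variable vanishes on all of $V'$, as claimed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Put $M=2^{B+1}$. By \eqref{eq:cauchy}, all nonzero inputs and values have
modulus in $[1/M,M]$. We claim that there is a $\Lambda=2^{O(BT^3)}$, with
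$\Lambda\ge4M^3$, such that moving the operands of an operation by at most
$\eta\le\Lambda^{-2}$ moves its result analytically, and by at most
$\Lambda\eta$. For the field operations the factor $4M^3$ suffices.

Consider a root step for a polynomial $F$ of degree $k\le T$. Its complex roots
have modulus at most $2M$, and its discriminant has modulus at least $1/M$. So
distinct roots are at distance at least $\sigma=(4M)^{-k^2}$. On a circle of
radius $\lambda\le\sigma/4$ around a root we have
$|F|\ge\lambda(\sigma/2)^{k-1}$, while the perturbation changes $F$ by at most
$k(3M)^k\eta$. Take $\Lambda>k(3M)^k(4/\sigma)^k$ and
$\lambda=\Lambda\eta\le\sigma/4$.

By Rouch\'e's theorem, each of these $k$ disjoint circles encloses exactly one
root of the perturbed polynomial. That root is simple, and therefore analytic
in the coefficients. For real coefficients, a circle with real center encloses
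a real root, by symmetry, and the other circles miss the real axis. So the
number and order of the real roots are preserved. The discriminant is the
product of the squared differences of the roots. It stays nonzero, and
enlarging $\Lambda$ by a factor $2^{O(Bk^2)}$ bounds its change too.

Choose $c_0$ so that $\rho\le\frac12\Lambda^{-T-2}$. By induction along the
run, on the polydisc of radius $2\rho$ all values move by at most
$\Lambda^{-2}\le2^{-B-2}$.
\end{proof}

The next proof uses the auxiliary function and extrapolation method of Gelfond
and Schneider \citep[see][]{Lang66}. The principle that an analytic arc with
many rational points lies on a curve of low degree also underlies \citet{BP89}.

\begin{proof}[Proof of Lemma~\ref{lem:algebraic}]
Put $B_k=(Ek)^c$ and
\[
 B=B_E=E^{2c},\qquad D=B^8,\qquad h=B^{10},\qquad J=B^{12}.
\]
Let $\Psi\in\ZZ[\zeta,Y]$ have degree less than $D$ in each variable and
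coefficients of modulus at most $2^h$. Write
$G(\zeta)=\Psi(\zeta,f(\zeta))=\sum_jg_j\zeta^j$. On $|\zeta|\le4$ we have
$|G|\le D^22^h4^D\le2^{2h}$. So the $g_j$ are real and
$|g_j|\le2^{2h}4^{-j}$.

\emph{Nonzero values are not too small.} Let $\zeta=j/2^k$ with $j\in[2^k]$,
and let $\alpha=f(\zeta)$. The polynomial $F(Y)=2^{kD}\Psi(\zeta,Y)$ has
integer coefficients whose moduli sum to at most $W=D^22^{h+kD}$. If
$F(\alpha)\ne0$, then its resultant with the minimal polynomial of $\alpha$ is
a nonzero integer. Bounding the leading coefficient by $2^{B_k}$ and the other
conjugates by \eqref{eq:cauchy} gives
$1\le|F(\alpha)|\,(W2^{(B_k+1)D})^{B_k}$. Since $k\le B_k$, it follows that
\begin{equation}
\label{eq:liouville}
 G(j/2^k)=0\qquad\text{or}\qquad|G(j/2^k)|\ge2^{-4B_k(h+B_kD)} .
\end{equation}

\emph{Choice of $\Psi$.} There are more than $2^{hD^2}=2^{B^{26}}$ such
polynomials with coefficients in $\{0,\dots,2^h\}$. The possible vectors
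$(g_0,\dots,g_{J-1})$ are covered by $2^{J(2h+1+J)}\le2^{2B^{24}}$ cubes of
side $2^{-J}$. So two of the polynomials fall in the same cube. Let $\Psi$ be
their difference. Then for $|\zeta|\le1$ and large $E$,
\[
 |G(\zeta)|\le J2^{-J}+2^{2h+1}4^{-J}<2^{-8B^{11}}\le2^{-4B(h+BD)} .
\]
By \eqref{eq:liouville} with $k=E$, the function $G$ vanishes at $j/2^E$ for
all $j\in[2^E]$.

\emph{Extrapolation.} Suppose that $k\ge E$ and $G(j/2^k)=0$ for all
$j\in[2^k]$. Apply the maximum principle on $|\zeta|\le4$ to
$G(\zeta)/\prod_j(\zeta-j/2^k)$. This gives $|G|\le2^{2h}3^{-2^k}$ on $[0,1]$.
The quantity $2h+4B_{k+1}(h+B_{k+1}D)$ is at most $k^{O(c)}$, so it is less
than $2^k$ when $E_0$ is large. By \eqref{eq:liouville}, $G(j/2^{k+1})=0$ for
all $j\in[2^{k+1}]$. By induction $G$ vanishes on a dense subset of $[0,1]$,
and so $G\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{thm:sum}}
\label{app:factoring}

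Suppose that a polynomial time machine decides $\mathrm{Sum}(g)$. We use its
correctness only away from ties. Call a polynomial or an integer \emph{easy} if
it is computed by $\poly(n)$ ring operations from $1$, its variables, and the
generators of its coefficient ring. Implied constants depend only on $g$ and
the machine.

\paragraph{1. The coefficient ring.}
The constants of the machine and the coefficients of $m$ generate a field
$\QQ(\theta)(\omega)$. Here $\theta$ is a finite, possibly empty, tuple of
algebraically independent reals. We may choose $\omega$ to have a monic minimal
polynomial over $\ZZ[\theta]$, of degree $e'$. The ring $R=\ZZ[\theta][\omega]$
is free of rank $e'$ over $\ZZ[\theta]$, and every constant is a quotient of
elements of $R$. Replacing $g$ by $\lambda g$ for a suitable positive
$\lambda\in\ZZ[\theta]$ only rescales the $c_i$. So we may assume that
$m\in R[a,y]$, still monic in $y$.

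\paragraph{2. An easy polynomial that vanishes on the ties.}
Fix $n$, and represent each value of the machine by a numerator and a
denominator in $R[\ab,\cb,z]$. These are easy, and finitely many occur. Some
nonzero numerator $P$ satisfies
\begin{equation}
\label{eq:tie}
 P\Bigl(\ab,\cb,\sum_ic_ig(a_i)\Bigr)=0
 \qquad\text{on }I^n\times(0,\infty)^n .
\end{equation}
Otherwise, by analyticity, there is a tie at which no nonzero numerator
vanishes. The run is then constant near that tie, although inputs on its two
sides have different answers.

Divide $P(\ab,\cb,\sum_ic_iy_i)$ successively by the monic polynomials
$m(a_i,y_i)$. The remainder has coefficients in $R$, has degree less than $e$
in each $y_i$, and vanishes when $y_i=g(a_i)$. Since $m$ is irreducible, the
functions $a^lg(a)^j$ with $l\ge0$ and $0\le j<e$ are linearly independent over
$\RR$. So are their products in separate variables. Hence the remainder is
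zero, and
\begin{equation}
\label{eq:ideal}
 P\Bigl(\ab,\cb,\sum_ic_iy_i\Bigr)\in
 \bigl(m(a_1,y_1),\dots,m(a_n,y_n)\bigr)\subseteq R[\ab,\cb,\mathbf y].
\end{equation}

Let $\bar P\in\ZZ[\theta,\ab,\cb,z]$ be the norm of $P$, that is, the
determinant of multiplication by $P$ in the basis
$1,\omega,\dots,\omega^{e'-1}$. It is nonzero and is a multiple of $P$. It is
easy because $e'$ is constant. Let $\bar\Delta(\theta,a)$ be the norm of the
discriminant of $m$ with respect to $y$. This is a fixed nonzero polynomial and
a multiple of that discriminant. From now on we treat $\theta$ as variables.

\paragraph{3. The $\tau$-conjecture.}
Suppose $m=y^2-a$. By \eqref{eq:ideal}, the polynomial
$\bar P(\theta,b_1^2,\dots,b_n^2,\cb,z)$ vanishes at all the values
$z=\sum_i\pm c_ib_i$. Its degree is at most $2^{\poly(n)}$. By
Schwartz--Zippel, there are integers $\theta,b_i,c_i$ with $\poly(n)$ bits for
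which it remains a nonzero polynomial in $z$ and the signed sums are distinct.
The result is an easy polynomial with $2^n$ integer roots, which refutes the
$\tau$-conjecture.

\paragraph{4. An easy integer with many prime factors.}
We return to general $g$ and put $\kappa=(ee')!$. Choose the following integers
independently and uniformly from $[W]$:
\begin{itemize}
\item the entries of $\theta$ and $\ab$;
\item the lower coefficients of a monic $H\in\ZZ[X]$ of degree $\kappa$;
\item the coefficients of $c_1,\dots,c_n,z\in\ZZ[X]$, each of degree less than
$\kappa$.
\end{itemize}
Let $M\in\ZZ$ be the determinant of multiplication by
$\bar P(\theta,\ab,\cb,z)$ on $\ZZ[X]/(H)$. Since $\kappa$ is constant, $M$ is
an easy polynomial in the chosen integers. It is a nonzero polynomial, because
it equals $\bar P^\kappa$ when the $c_i$ and $z$ have degree zero. We take
$W=2^{\poly(n)}$ so large that $\Pr[M=0]=o(1)$, and that modulo each prime
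$p\le2^n$ the chosen integers are jointly uniform up to total variation $o(1)$.

Let $\ell_0=\lfloor\sqrt n\rfloor$, and fix a prime $p$ with
$n^2\le p\le2^{\ell_0}$. At least a fraction $1/(2\kappa)$ of the monic
polynomials of degree $\kappa$ over $\FF_p$ are irreducible. For large $n$ the
polynomial $\bar\Delta$ is nonzero modulo $p$, so on uniform residues it
vanishes with probability $O(1/p)$. Hence, with probability at least
$1/(2\kappa)-o(1)$, the polynomial $H$ is irreducible modulo $p$ and
$p\nmid\bar\Delta(\theta,a_i)$ for all $i$. We may now work with exactly
uniform residues and condition on such $H,\theta,\ab$.

The ring $\FF_p[X]/(H)$ is the field $\FF_q$ with $q=p^\kappa$. It contains
every extension of $\FF_p$ of degree at most $ee'$. So the residues of $\theta$
extend to a homomorphism $R\to\FF_q$, and each $m(a_i,\cdot)$ splits over
$\FF_q$. Its discriminant is nonzero, so it has two distinct roots
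$y_i^0,y_i^1$. The elements $c_i$ and $z$ are still independent and uniform in
$\FF_q$. The $2^n$ linear forms
\[
 z-\sum_ic_iy_i^{\sigma_i},\qquad\sigma\in\{0,1\}^n,
\]
are pairwise linearly independent. So their values are uniform and pairwise
independent. By Chebyshev's inequality, one of them is zero with probability at
least $1-q/2^n=1-o(1)$. In that case \eqref{eq:ideal} shows that $\bar P$
vanishes in $\FF_q$, and therefore $p\mid M$.

These estimates are uniform in $p$, and only an $o(1)$ fraction of the primes
up to $2^{\ell_0}$ are below $n^2$. By averaging, for every large $n$ there is
an easy integer $M\ne0$ divisible by at least a fraction $\gamma=1/(3\kappa)$
of the primes up to $2^{\ell_0}$.

\paragraph{5. Factoring.}
Let $\varphi(\ell)$ be the fraction of the primes up to $2^\ell$ that divide
$M$. Since $|M|\le2^{2^{\poly(n)}}$, the integer $M$ has at most
$2^{\poly(n)}$ prime factors. So there is a least $\ell>\ell_0$ with
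$\varphi(\ell)<\gamma$, and $\ell\le\poly(n)$. For large $\ell$, there are at
most three times as many primes up to $2^\ell$ as up to $2^{\ell-1}$. Hence
$\gamma/3\le\varphi(\ell)<\gamma\le1/2$.

For independent uniform primes $p,p'\le2^\ell$, exactly one of them divides $M$
with probability $2\varphi(\ell)(1-\varphi(\ell))\ge\gamma/3$. Evaluating the
program for $M$ modulo $pp'$ and taking the greatest common divisor with $pp'$
then gives that prime. Since $\ell>\sqrt n$, this is a Boolean circuit of size
$\poly(\ell)$. We obtain such circuits for arbitrarily large $\ell$, which
refutes the factoring assumption. \qed

\end{document}
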